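\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{exa}[thm]{Example}

\newcommand{\Aff}{\mathbf A}
\newcommand{\Pro}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\DD}{\mathbb D}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\cdh}{\mathrm{cdh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fib}{fib}
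\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Strict homotopy invariance on singular schemes\\
and a moving lemma over valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Panin showed that the Nisnevich sheaves attached to a cohomology theory on smooth
varieties over a field are strictly homotopy invariant. For theories represented by
motivic spectra we extend this to arbitrary schemes over a noetherian base, using the
cdh topology. One injectivity condition on valuation rings is necessary and sufficient
for the cohomology of the cdh sheaves to be homotopy invariant and to satisfy Milnor
excision. It holds for every motivic spectrum over a perfect field, for $K$-theory with
finite coefficients over $\ZZ$, and for certain theories whose Cousin complexes are not
exact. We also show that perfect fields are essentially the only bases over which all
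motivic spectra have strictly homotopy invariant cdh sheaves.

No prime is inverted and no resolution of singularities is used. The main tool is a
moving lemma for divisors on the non-archimedean unit disc.
\end{abstract}

\section{Main results}

Let $S$ be a noetherian scheme of finite Krull dimension, and let $Sch/S$ be the category
of quasi-compact quasi-separated $S$-schemes. A motivic spectrum $E\in SH(S)$ defines a
cohomology theory
$$A^n(X)=\mathrm{Hom}_{SH(X)}(\one_X,E_X[n]),\qquad X\in Sch/S.$$
Write $\cA^n$ for the cdh sheafification of $A^n$. We call $\cA^n$ \emph{strictly homotopy
invariant} if $H^i_{\cdh}(X,\cA^n)\to H^i_{\cdh}(\Aff^1_X,\cA^n)$ is bijective for all $i$
and all $X\in Sch/S$, and \emph{homotopy invariant} if this holds for $i=0$.

\begin{thm}\label{main}
For $E\in SH(S)$ the following conditions are equivalent.
\begin{itemize}
\item[\rm(a)] For every henselian valuation ring $W$ over $S$, every prime $\fp\subset W$
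and every $n$, the map $A^n(W)\to A^n(W_\fp)\oplus A^n(W/\fp)$ is injective.
\item[\rm(b)] For every $n$ the sheaf $\cA^n$ is strictly homotopy invariant on $Sch/S$,
and $R\Gamma_{\cdh}(-,\cA^n)$ satisfies Milnor excision.
\end{itemize}
Both hold if $E$ has the following lifting property.
\begin{itemize}
\item[\rm(L)] For every henselian valuation ring $W$ over $S$ with residue field $\kappa$
and every $n$, the map $A^n(W)\to A^n(\kappa)$ is surjective.
\end{itemize}
\end{thm}

\begin{cor}\label{perfect}
Let $k$ be a perfect field and let $E\in SH(k)$ be arbitrary. Then every $\cA^n$ is strictly
homotopy invariant on $Sch/k$. For a smooth $k$-variety $X$ one has
$$H^i_{\mathrm{Zar}}(X,\cA^n_{\mathrm{Zar}})=H^i_{\mathrm{Nis}}(X,\cA^n_{\mathrm{Nis}})
=H^i_{\cdh}(X,\cA^n).$$
\end{cor}

\begin{cor}\label{mixed}
{\rm(1)} For all $m\ge1$ and all $n$, the cdh sheafification of $K_n(-;\ZZ/m)$ is strictly
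homotopy invariant on $Sch/\ZZ$.

{\rm(2)} Let $j:\Spec\QQ\to\Spec\ZZ_{(p)}$ be the inclusion. Then {\rm(b)} holds for
$j_!E'$, for every $E'\in SH(\QQ)$.
\end{cor}

One would like to have strict homotopy invariance with no condition at all. The next result
says exactly when this is possible.

\begin{thm}\label{sharp}
The following conditions on $S$ are equivalent.
\begin{itemize}
\item[\rm(i)] For all $E\in SH(S)$ and all $n$, the sheaf $\cA^n$ is strictly homotopy invariant.
\item[\rm(ii)] For all $E\in SH(S)$ and all $n$, the sheaf $\cA^n$ is homotopy invariant.
\item[\rm(iii)] $S_{red}$ is a finite disjoint union of spectra of perfect fields.
\end{itemize}
\end{thm}

The model for these statements is Panin's theorem \cite[Thm.~1.1]{P}; see also Morel
\cite{M1}. It concerns smooth varieties over a field and rests on the exactness of Cousin
complexes. Over a general base its Nisnevich analogue is false \cite{Ay1}, and there are
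substitutes with a loss given by the dimension of the base \cite{SS,DKO,BK}. The cdh
cohomology of homotopy invariant sheaves with transfers over a field was treated in
\cite{FV,SV} assuming resolution of singularities, and in \cite{K} after inverting the
characteristic. Integral results are known for particular theories, notably $K$-theory
\cite{KM} and motivic cohomology \cite{BEM}.

Resolution in positive characteristic has recently been announced: see \cite{T}, and
\cite{JS}, where a formalized proof is reported. We do not rely on this. Granting it,
$A^n(W)$ embeds in $A^n(\Frac W)$ in the situation of Corollary~\ref{perfect}, and that
corollary then needs only the formal part of our argument. No such shortcut exists for
Theorem~\ref{main}, which applies even to nonzero sheaves vanishing on all fields
(Example~\ref{invisible}).

Two limitations should be stated. Panin's axioms allow theories that are not represented
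in $SH$, whereas we use representability to obtain transfers and Milnor excision. Also, we
do not claim that (a) is necessary for strict homotopy invariance alone.

Theorem~\ref{main} is reduced to a statement about the affine line over a henselian
valuation ring of rank one. That statement follows from a reciprocity law
(Theorem~\ref{reciprocity}), which comes from a moving lemma (Lemma~\ref{moving}) and the
following multiplicative partition of unity. The terms are defined in Section~\ref{s:disc}.

\begin{thm}[Geometric]\label{geometric}
Let $V$ be a henselian valuation ring of rank one with countable value group. Let
$\mathcal U$ be an open cover of the Berkovich unit disc over $\Frac V$. Then
$$\frac z{z-1}=f_1f_2$$
with admissible rational functions $f_1,f_2$, where each $\supp f_i$ lies in a finite
disjoint union of domains, each contained in a member of $\mathcal U$.
\end{thm}

Several ideas are borrowed. The reduction to rank one by excision comes from
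\cite{BM,EHIK1} and is used in the same way in \cite{BEM}. The theory $R$ of
Section~\ref{s:R} is a form of nearby cycles, and its use on the disc was suggested by the
rigid motives of Ayoub \cite{Ay2} and Scholze \cite{Sch}. Comparing two points by summing
transfers over a moving divisor goes back to Suslin \cite{Su}.

Section~\ref{s:recall} collects what we need about motivic spectra. Section~\ref{s:disc}
proves Theorem~\ref{geometric}, and Section~\ref{s:R} introduces $R$. The moving lemma is
in Section~\ref{s:moving}. Theorem~\ref{main} and its corollaries are proved in
Section~\ref{s:strict}, and Theorem~\ref{sharp} in Section~\ref{s:sharp}. A lemma on
valuations is postponed to the Appendix.

\section{Motivic spectra and transfers}\label{s:recall}

Let $E(X)$ be the mapping spectrum from $\one_X$ to $E_X$, so that $A^n(X)=\pi_{-n}E(X)$.
We often write a ring in place of its spectrum. A functor on $Sch/S$ is \emph{finitary} if
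it takes cofiltered limits with affine transition maps to colimits. It satisfies
\emph{Milnor excision} if it takes the square of rings $B,B',B/I,B'/I'$ to a cartesian
square whenever $B\to B'$ maps the ideal $I$ bijectively onto an ideal $I'$. For a prime
$\fp$ of a valuation ring $W$, the rings
\begin{equation}\label{vsquare}
W,\quad W_\fp,\quad W/\fp,\quad \kappa(\fp)
\end{equation}
form such a square. We use the following known facts.

\begin{itemize}
\item[(E1)] $E(-)$ is a finitary $\Aff^1$-invariant cdh sheaf. In particular it takes
elementary Nisnevich squares and abstract blow-up squares to cartesian squares, and
$E(X)=E(X_{red})$ \cite[Prop.~3.7]{C}, \cite[\S2.1]{EHIK1}.
\item[(E2)] $E(-)$ satisfies Milnor excision \cite[Cor.~1.2]{EHIK2}.
\item[(E3)] Henselian valuation rings form a conservative family of points for the cdh
topology \cite{GK}. Their localizations and quotients at primes are again henselian
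valuation rings. The functor $R\Gamma_{\cdh}(-,\cA^n)$ is finitary, and its value on such a
ring $W$ is $A^n(W)$ in degree zero.
\item[(E4)] If $X$ has finite valuative dimension $d$, then its cdh cohomological dimension
is at most $d$, and the spectral sequence
$E_2^{i,n}=H^i_{\cdh}(X,\cA^n)\Rightarrow A^{i+n}(X)$ converges. For a valuation ring $V$
of rank $r$, the scheme $\Aff^1_V$ has valuative dimension $r+1$ \cite[\S\S2.3--2.4]{EHIK1}.
\item[(E5)] A finitary cdh sheaf of complexes on $Sch/S$ satisfies Milnor excision if it
takes \eqref{vsquare} to a cartesian square for all henselian $W$ \cite[Thm.~A]{EHIK1}.
\end{itemize}

\begin{lem}\label{ss}
Let $V$ be a henselian valuation ring over $S$ of rank at most one. If the maps
$A^n(V)\to\cA^n(\Aff^1_V)$ are bijective for all $n$, then $H^i_{\cdh}(\Aff^1_V,\cA^n)=0$
for all $n$ and all $i>0$. They are bijective if $V$ is a field.
\end{lem}

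\begin{proof}
Use (E4) for $\Aff^1_V$. The edge map $A^n(V)=A^n(\Aff^1_V)\to E_2^{0,n}$ is injective,
being split by the zero section. So $E_\infty^{i,n}=0$ for $i>0$. The only possible
differentials are $E_2^{0,n}\to E_2^{2,n-1}$. They vanish if the edge maps are surjective,
and their targets vanish if $V$ is a field.
\end{proof}

For a monic polynomial $P\in\cO(X)[z]$ let $Z_P\subset\Aff^1_X$ be its zero scheme. The
next lemma holds for a motivic spectrum over any base.

\begin{lem}\label{transfer}
There are homomorphisms $\tr_P:A^n(Z_P)\to A^n(X)$ such that
\begin{itemize}
\item[\rm(1)] $\tr_P$ commutes with base change in $X$;
\item[\rm(2)] $\tr_{z-c}$ is induced by the isomorphism $Z_{z-c}\cong X$;
\item[\rm(3)] $\tr_{Q^2H}(\alpha)=\tr_{Q^2}(\alpha|_{Z_{Q^2}})+\tr_H(\alpha|_{Z_H})$ for
monic $Q$ and $H$.
\end{itemize}
\end{lem}

\begin{proof}
These are the usual framed transfers. Let $T=\Aff^1/\Gm$. Let $\iota:Z\to\Aff^1_X$ be a
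closed subscheme, finite over $X$ and containing $Z_P$, with complement $U$. In
$SH(\Aff^1_X)$ the function $P$ defines a map
$c_P:\iota_*\one=\Sigma^\infty(\Aff^1_X/U)\to T$. For $\alpha\in A^n(Z)$ consider
$$\iota_*\one\xrightarrow{\ \alpha\ }\iota_*\iota^*E[n]=\iota_*\one\otimes E[n]
\xrightarrow{\ c_P\ }T\otimes E[n].$$
This is a class on $\Aff^1_X/U=\Pro^1_X/(\Pro^1_X-Z)$. Its pull-back to
$\Pro^1_X/\infty\simeq T$ is an element $\tr_P(\alpha)\in A^n(X)$. It depends only on
$\alpha|_{Z_P}$, is additive in $\alpha$ and in $c_P$, and satisfies (1). Property (2) is
clear for $c=0$, and the homotopy $z-\lambda c$ gives the general case.

For (3) take $Z=Z_{Q^2H}$. A unit $a$ on $U$ gives a stable map $[a]:\one_U\to(\Gm,1)$, and
$c_P$ is the image of $[P]$ under the boundary map of the pair $(\Aff^1_X,U)$. So it
suffices to check $[Q^2H]=[Q^2]+[H]$, a consequence of Morel's relations \cite{M2}. Indeed,
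the splitting $\Sigma^\infty_+\Gm=\one\oplus(\Gm,1)$ gives $[ab]=[a]+\langle a\rangle[b]$,
where $\langle a\rangle$ is induced by multiplication by $a$ on $T\simeq\Pro^1/\infty$.
Multiplication by $Q^2$ on $\Pro^1_U$ is given by $\mathrm{diag}(Q,Q^{-1})$, which is a
product of elementary matrices. Hence $\langle Q^2\rangle=1$.
\end{proof}

\section{The unit disc and proof of Theorem \ref{geometric}}\label{s:disc}

In Sections \ref{s:disc}--\ref{s:moving}, $V$ is a henselian valuation ring of rank one with
countable value group. Let $K$ be its fraction field, $\kappa$ its residue field, and
$t\in V$ a nonzero nonunit. The absolute value extends uniquely to $\bar K$, and
$|\bar K^\times|$ is a countable dense subgroup of $\mathbb R_{>0}$.

The \emph{Berkovich unit disc} $\DD$ is the set of multiplicative seminorms
$x:P\mapsto|P(x)|$ on $K[z]$ that extend the absolute value of $K$ and satisfy
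$|z(x)|\le1$; see \cite{Be}. It has the topology of pointwise convergence, and it is compact
Hausdorff by Tychonoff's theorem. Every $f\in K(z)$ gives a continuous map
$|f|:\DD\to[0,\infty]$. Let $K_x$ be the fraction field of $K[z]/\ker x$, with valuation
ring $V_x$, maximal ideal $\fm_x$ and residue field $\kappa_x$. Let $V_x^h$ be the
henselization of $V_x$. We call $x$ \emph{rigid} if $\ker x\ne0$. In that case $K_x/K$ is
finite and $V_x=V_x^h$. Otherwise $K_x=K(z)$.

\begin{defn}
A \emph{chart} is a subring $B=V[z,g_1,\dots,g_l]$ of $K(z)$. Its \emph{domain} is
$\DD(B)=\{x\in\DD:|g_i(x)|\le1\text{ for all }i\}$. It is a \emph{chart at $x$} if $\DD(B)$
is a neighborhood of $x$. The filtered union of the charts at $x$ is
$$\cO_x=\{f\in K(z):|f|\le1\text{ near }x\}.$$
\end{defn}

A point $x\in\DD(B)$ gives a homomorphism $B\to V_x$. We have
$\DD(BB')=\DD(B)\cap\DD(B')$. For $0\neq P\in K[z]$ and $\rho\in|\bar K^\times|$ the sets
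$\{|P|\le\rho\}$ and $\{|P|\ge\rho\}$ are domains. So every point has a neighborhood basis
of domains. Moreover,
\begin{equation}\label{alg}
\cO_x=\{f:|f(x)|\le1\}\quad\text{if $\kappa_x$ is algebraic over $\kappa$.}
\end{equation}
Indeed, if $|f(x)|\le1$, then $|h(f)|<1$ at $x$, hence near $x$, for some monic polynomial
$h$ over $V$. This forces $|f|\le1$ near $x$.

\begin{defn}
A function $f\in K(z)$ is \emph{admissible} if $f(\infty)=1$ and all its zeros and poles in
$\bar K$ have absolute value at most $1$. Equivalently, $f=F/G$ where $F,G\in V[z]$ are
monic, of the same degree and coprime in $K[z]$. Its \emph{support} is the compact set
$\supp f=\{x\in\DD:|f(x)-1|\ge1\}$.
\end{defn}

The next lemma is proved in the Appendix.

\begin{lem}\label{type3}
Let $P\in V[z]$ be monic and irreducible, and let $\rho\in(0,1)$ with
$\rho\notin|\bar K^\times|$.
\begin{itemize}
\item[\rm(1)] There is exactly one $x\in\DD$ with $|P(x)|=\rho$. It is not rigid, and
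$\kappa_x$ is algebraic over $\kappa$.
\item[\rm(2)] For $y\in\DD$ one has $|P(y)|\le\rho$ if and only if $|F(y)|\le|F(x)|$ for
all $F\in K[z]$.
\item[\rm(3)] For $\Lambda=K[z]\cap V_x$ one has $(\Lambda/t\Lambda)_{red}=\kappa_x$.
\end{itemize}
\end{lem}

\begin{lem}\label{cells}
Let $\mathcal U$ be an open cover of $\DD$. There are pairs $(P_i,\rho_i)$, $1\le i\le m$,
as in Lemma~\ref{type3}, whose points $x_i$ are pairwise distinct, such that every
\emph{cell}
$$U_\varepsilon=\{\,|P_i|\le\rho_i\text{ if }\varepsilon_i=-,\ \
|P_i|\ge\rho_i\text{ if }\varepsilon_i=+\,\},\qquad\varepsilon\in\{\pm\}^m,$$
is contained in a member of $\mathcal U$.
\end{lem}

\begin{proof}
If a monic irreducible $P\in K[z]$ is not in $V[z]$, then all its roots have absolute value
greater than $1$, so $|P|$ is constant on $\DD$. Thus the topology is defined by the
functions $|P|:\DD\to[0,1]$ with $P\in V[z]$ monic and irreducible. Therefore each point
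satisfies a finite system of strict inequalities $|P|<\rho$ or $|P|>\rho$, with $(P,\rho)$
as in Lemma~\ref{type3}, whose non-strict version defines a subset of a member of
$\mathcal U$. The solution sets of finitely many such strict systems cover $\DD$. Take all
the pairs occurring in them.

A point of a cell satisfies one of these strict systems, and then the whole cell satisfies
its non-strict version. If two pairs have the same point, they define the same sets
$\{|P|\le\rho\}$ and $\{|P|\ge\rho\}$ by Lemma~\ref{type3}, and we discard one of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
Take $P_i,\rho_i,x_i$ from Lemma~\ref{cells}. For numbers $\delta<1$ and
$\rho_i'<\rho_i<\rho_i''<1$, with $\delta,\rho_i',\rho_i''\in|\bar K^\times|$, put
$$C_0=\{|z-1|\le\delta\},\qquad C_i=\{\rho_i'\le|P_i|\le\rho_i''\}\quad(1\le i\le m).$$
These compact domains shrink to the distinct points $1,x_1,\dots,x_m$. So we can choose
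them pairwise disjoint, each inside a member of $\mathcal U$. Choose $a\ge1$ and
$b_i',b_i''\in K^\times$ with $\rho_i'<|b_i'|^{1/a}<\rho_i<|b_i''|^{1/a}<\rho_i''$, and set
$$e=\sum_{i=1}^m\left(\frac1{1+(P_i^a/b_i'')^N}-\frac1{1+(P_i^a/b_i')^N}\right).$$
As $N\to\infty$, the $i$-th summand tends to $1$ at $x_i$. It tends to $0$ uniformly where
$|P_i|\notin[\rho_i',\rho_i'']$, which includes all $\alpha\in\bar K$ with $|\alpha|>1$.
Fix $N$ so large that $|e(x_i)-1|<|z(x_i)|$ for all $i$, and that $|e|<\delta$ both at these
$\alpha$ and on $\DD-\bigcup_{i\ge1}C_i$. Put
$$f_2=1+\frac e{z-1},\qquad f_1=\frac z{z-1}\,f_2^{-1}=\Bigl(1+\frac{e-1}z\Bigr)^{-1}.$$
Then $f_2(\infty)=1$, and $|f_2(\alpha)-1|<1$ for $|\alpha|>1$. So $f_2$ is admissible, and
hence so is $f_1$. By construction $\supp f_2\subset C_0\sqcup\dots\sqcup C_m$.

The compact set $\supp f_1$ contains no $x_i$. Hence on this set $|P_i|$ avoids an open
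interval $(\mu_i',\mu_i'')$ containing $\rho_i$, with endpoints in $|\bar K^\times|$.
Imposing one of the conditions $|P_i|\le\mu_i'$, $|P_i|\ge\mu_i''$ for each $i$ gives $2^m$
pairwise disjoint domains. They cover $\supp f_1$, and each lies in a cell.
\end{proof}

\section{A cohomology theory on the disc}\label{s:R}

Now let $V$ be a ring over $S$, and let $E\in SH(S)$ be arbitrary. For a $V$-scheme $X$ put
$X_0=X\otimes_VV/t$ and
$$\tilde E(X)=\fib\bigl(E(X)\to E(X_0)\bigr),\qquad
R(X)=\fib\bigl(E(X)\to E(X_K)\oplus E(X_0)\bigr).$$
Write $\tilde A^n=\pi_{-n}\tilde E$ and $R^n=\pi_{-n}R$. There are maps
$R^n\to\tilde A^n\to A^n$ and exact sequences
\begin{gather}
A^{n-1}(X_K)\oplus A^{n-1}(X_0)\xrightarrow{\partial}R^n(X)\to A^n(X)\to
A^n(X_K)\oplus A^n(X_0),\label{seq1}\\
A^{n-1}(X_K)\xrightarrow{\partial}R^n(X)\to\tilde A^n(X).\label{seq2}
\end{gather}
By the localization triangle, $\tilde E$ is represented by $j_!E_K\in SH(V)$, where
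$j:\Spec K\to\Spec V$. So $\tilde A^n$ is homotopy invariant and has the transfers of
Lemma~\ref{transfer}.

The functor $R$ is a finitary cdh sheaf, and it vanishes on schemes on which $t$ is
invertible or nilpotent. By (E1) it therefore inverts the following morphisms:
\begin{itemize}
\item[(R1)] proper morphisms inducing an isomorphism of reduced generic fibres; also, by
passing to the limit, integral ring extensions $B\subset B'$ with $B[1/t]=B'[1/t]$;
\item[(R2)] \'etale morphisms $X'\to X$ with $X_0'\cong X_0$.
\end{itemize}

Let $Z$ be a separated $V$-scheme of finite type. A \emph{rigid point} of $Z$ is a closed
point $w\in Z_K$ that extends to a morphism $\Spec V_w\to Z$, where $V_w$ is the valuation
ring of its residue field $K_w$. The \emph{value} of $r\in R^n(Z)$ at $w$ is its pull-back
$r(w)\in R^n(V_w)$. The rigid points of a chart $B$ are the rigid points of $\DD(B)$.

\begin{lem}\label{points}
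{\rm(1)} If $Z$ is affine of finite type over $V$ and $Z_K$ is finite, then taking values
identifies $R^n(Z)$ with $\bigoplus_wR^n(V_w)$, the sum over the rigid points of $Z$.

{\rm(2)} For every $x\in\DD$ the map $R^n(\cO_x)\to R^n(V_x^h)$ is bijective.
\end{lem}

\begin{proof}
(1) By (R1) we may replace $Z$ by the disjoint union of the reduced closures of the points
of $Z_K$. So let $Z=\Spec B$ with $V\subset B\subset K_w=B[1/t]$. The ring $BV_w$ is
integral over $B$, hence $R(B)=R(BV_w)$. This ring is $V_w$ if $w$ is rigid. Otherwise it is
$K_w$, on which $R$ vanishes.

(2) By (R2) and passage to the limit, $R(V_x)=R(V_x^h)$. Suppose that $x$ is not rigid. Then
$\fm_x\subset\cO_x\subset V_x$, and $\fm_x$ is the radical of $(t)$ in both rings. So (E2)
gives $\tilde E(\cO_x)=\tilde E(V_x)$. Since $\cO_x[1/t]=V_x[1/t]$, we get
$R(\cO_x)=R(V_x)$.

Suppose that $x$ is rigid. By \eqref{alg}, $\cO_x[1/t]$ is the local ring of $\Aff^1_K$ at
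$x$, and $\cO_x$ is the preimage of $V_x$ in it. By (E2) the maps
$E(\cO_x)\to E(\cO_x[1/t])$ and $E(V_x)\to E(K_x)$ have the same fibre. Since
$\cO_x/t=V_x/t$, we again get $R(\cO_x)=R(V_x)$.
\end{proof}

\begin{lem}\label{restrict}
Let $B_1,\dots,B_l$ be charts with pairwise disjoint domains, and let $r_j\in R^n(B_j)$. Let
$Z$ be an affine scheme of finite type over $\Aff^1_V$ whose rigid points all map into
$\bigcup_j\DD(B_j)$. Then there is $r\in R^n(Z)$ such that, for every rigid point $w$ with
image $y\in\DD(B_j)$, the value $r(w)$ is the pull-back of $r_j(y)$.
\end{lem}

\begin{proof}
Let $X\subset\Aff^1_V\times(\Pro^1)^N$ be the closure of the graph of the generators of all
the $B_j$. It is projective over $\Aff^1_V$, and $X_K=\Aff^1_K$. The open set
$X_j\subset X$ on which the generators of $B_j$ are finite maps to $\Spec B_j$. For a rigid
point $y\in\DD$, the morphism $\Spec V_y\to X$ lands in $X_j$ if and only if
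$y\in\DD(B_j)$.

Let $Y$ be the schematic closure of $Z_K$ in $Z\times_{\Aff^1_V}X$, and let $Y_j\subset Y$
be the preimage of $X_j$. By (R1), $R(Z)=R(Y)$. Since $Y$ is flat and of finite type over
$V$, each closed point of $Y_0$ is the specialization of a rigid point. (On an irreducible
component through the point, lift a system of parameters of the special fibre, and apply
going-down to the resulting quasi-finite map to $\Aff^d_V$.) Hence each closed point of
$Y_0$ lies in exactly one $Y_j$. So (R2) applies to $\coprod_jY_j\to Y$, and
$R^n(Z)=\bigoplus_jR^n(Y_j)$. Let $r$ correspond to the pull-backs of the $r_j$.
\end{proof}

\section{A moving lemma}\label{s:moving}

We keep the notation of Section~\ref{s:R} and fix $n$.

\begin{defn}
A \emph{family} $\sigma$ assigns an element $\sigma(y)\in\tilde A^n(V_y)$ to each rigid
point $y\in\DD$. It \emph{lifts} on a domain $U$ if there are a chart $B$ with $\DD(B)=U$
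and a class $r\in R^n(B)$ such that $r(y)$ maps to $\sigma(y)$ for all rigid $y\in U$. It is
\emph{locally liftable} if every point of $\DD$, rigid or not, has a neighborhood which is a
domain on which $\sigma$ lifts.
\end{defn}

If $\sigma$ lifts on $\DD(B)$, then it lifts on every smaller domain $\DD(B')=\DD(BB')$.

\begin{constr}\label{tau}
Let $\sigma$ be locally liftable and let $P\in V[z]$ be monic. By Lemma~\ref{points}(1)
there is $r\in R^n(Z_P)$ whose value at each zero $y$ of $P$ maps to $\sigma(y)$. By
\eqref{seq2}, two choices of $r$ differ by the boundary of an element of
$\bigoplus_yA^{n-1}(K_y)=A^{n-1}((Z_P)_K)$. So the image $\sigma_P\in\tilde A^n(Z_P)$ of $r$
is well defined. Put
$$\tau(P)=\tr_P(\sigma_P)\in\tilde A^n(V).$$
If $P'$ divides $P$, then $\sigma_P$ restricts to $\sigma_{P'}$. Thus Lemma~\ref{transfer}
gives
\begin{equation}\label{taurel}
\tau(z-c)=\sigma(c),\qquad\tau(Q^2H)=\tau(Q^2)+\tau(H).
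\end{equation}
\end{constr}

\begin{lem}[Moving lemma]\label{moving}
Let $\sigma$ be locally liftable, and let $f=F/G$ be admissible, with $F,G$ monic and
coprime. Suppose that $\supp f$ lies in a finite disjoint union of domains on each of which
$\sigma$ lifts. Then $\tau(HF)=\tau(HG)$ for every monic $H\in V[z]$.
\end{lem}

\begin{proof}
Let $r_j\in R^n(B_j)$ be the given lifts. The polynomial
$$P_\lambda=H\cdot\bigl(G+\lambda(F-G)\bigr)\in V[\lambda][z]$$
is monic in $z$. Its zero scheme $Z$ is the union of $Z'=\{G+\lambda(F-G)=0\}$ and
$Z''=\Aff^1\times Z_H$.

Let $w$ be a rigid point of $Z'$, and let $y\in\DD$ be its $z$-coordinate. Since
$|\lambda(w)|\le1$, we have $|G(y)|\le|F(y)-G(y)|$. As $F$ and $G$ have no common zero, this
means $y\in\supp f$. So Lemma~\ref{restrict} gives $r'\in R^n(Z')$ whose values are
pull-backs of values of the $r_j$.

Choose a class in $R^n(Z_H)$ as in Construction~\ref{tau}, taking the value $r_j(y)$ at the
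zeros $y$ of $H$ that lie in $\DD(B_j)$. Let $r''$ be its pull-back to $Z''$. By
coprimality, $Z'\cap Z''$ has finite generic fibre. The classes $r'$ and $r''$ have the same
values at its rigid points, so they agree on it by Lemma~\ref{points}(1). By descent for the
closed cover $Z=Z'\cup Z''$, some $r\in R^n(Z)$ restricts to both.

Let $\alpha\in\tilde A^n(Z)$ be the image of $r$. Its restrictions to $\lambda=0$ and
$\lambda=1$ are $\sigma_{HG}$ and $\sigma_{HF}$. Hence $\tau(HG)$ and $\tau(HF)$ are the two
restrictions of $\tr_{P_\lambda}(\alpha)\in\tilde A^n(\Aff^1_V)$. They are equal by homotopy
invariance.
\end{proof}

\begin{thm}\label{reciprocity}
Every locally liftable family satisfies $\sigma(0)=\sigma(1)$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{geometric} to the cover by the interiors of the domains on which $\sigma$
lifts, and write $f_i=F_i/G_i$. Two applications of Lemma~\ref{moving} give
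$\tau(HF_1F_2)=\tau(HG_1G_2)$ for every monic $H$. Since $f_1f_2=z/(z-1)$, there is a monic
$Q\in V[z]$ with $F_1F_2=zQ$ and $G_1G_2=(z-1)Q$. Taking $H=Q$ we get
$\tau(zQ^2)=\tau((z-1)Q^2)$. Now use \eqref{taurel}.
\end{proof}

\section{Strict homotopy invariance of the sheaves $\cA^n$}\label{s:strict}

Keep $V$ as above. For a $V$-scheme $X$ put
$$\cN(X)=\ker\bigl(\cA^n(X)\to\cA^n(X_K)\oplus\cA^n(X_0)\bigr).$$
There is a natural map $R^n(X)\to\cN(X)$. By (E3) and \eqref{seq1} it is surjective when $X$
is the spectrum of a henselian valuation ring.

\begin{lem}\label{detect}
Assume {\rm(a)}. Then the maps
$$\cN(\Aff^1_V)\to\prod_{x\in\DD}\cN(V_x^h)\qquad\text{and}\qquad
\cN(\cO_x)\to\cN(V_x^h)$$
are injective.
\end{lem}

\begin{proof}
Let $W$ be a henselian valuation ring over $V$. If $t$ is zero or invertible in $W$, then
$\cN(W)=0$. Otherwise put $\fp=\bigcap_it^iW$ and $\fq=\sqrt{tW}$. The ring
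$W'=(W/\fp)_\fq$ has rank one. Applying (a) twice, we embed $A^n(W)$ in
$A^n(W_\fp)\oplus A^n(W')\oplus A^n(W/\fq)$. Since $t$ is invertible in $W_\fp$ and zero in
$W/\fq$, the map $\cN(W)\to\cN(W')$ is injective. By (E3), sections of $\cN$ are therefore
detected on henselian valuation rings $W'$ of rank one in which $t$ is a nonzero nonunit.

A homomorphism $V[z]\to W'$ defines a point $x\in\DD$ and factors through $V_x^h$. This
proves the first assertion.

Now take a homomorphism $\cO_x\to W'$, and let $f\in K(z)$ with $|f(x)|\le1$. Then
$tf^N\in\cO_x$ for all $N$, so the image of $f$ in $W'[1/t]$ lies in $W'$. If $|f(x)|<1$,
then $f^N/t\in\cO_x$ for some $N$, so this image is a nonunit. If $f(x)=0$, then
$f/t^N\in\cO_x$ for all $N$, so the image is zero. Thus the homomorphism factors through a
local homomorphism $V_x\to W'$, and so through $V_x^h$.
\end{proof}

\begin{prop}\label{key}
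Assume {\rm(a)}. Then $s(0)=s(1)$ in $A^n(V)$ for every $s\in\cN(\Aff^1_V)$.
\end{prop}

\begin{proof}
By Theorem~\ref{reciprocity} it suffices to find a locally liftable family $\sigma$ such
that $\sigma(y)$ maps to $s(y)\in A^n(V_y)$ for all rigid $y$.

\emph{Step 1: local lifts.} Let $x\in\DD$. The restriction of $s$ to $V_x^h$ comes from
$R^n(V_x^h)$, hence from a class $r\in R^n(\cO_x)$ by Lemma~\ref{points}(2). By
Lemma~\ref{detect} the image of $r$ in $\cN(\cO_x)$ is the restriction of $s$. All these
functors are finitary. So there are a chart $B$ at $x$ and $r\in R^n(B)$ with image
$s|_B$.

Apply Lemma~\ref{cells} to the interiors of these domains $\DD(B)$. For each cell
$U_\varepsilon$ choose such a pair $(B_\varepsilon,r_\varepsilon)$ with $U_\varepsilon$ in
the interior of $\DD(B_\varepsilon)$. A point other than the $x_i$ lies in exactly one cell,
and in its interior. The point $x_i$ lies in exactly two cells, whose union is a
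neighborhood of $x_i$. Their indices $\varepsilon(i,+)$ and $\varepsilon(i,-)$ differ only
in the $i$-th sign, as indicated.

\emph{Step 2: the jump at $x_i$.} The class $r_{\varepsilon(i,+)}-r_{\varepsilon(i,-)}$ has
zero image in $A^n(V_{x_i}^h)$. By \eqref{seq1} we can write, in $R^n(V_{x_i}^h)$,
$$r_{\varepsilon(i,+)}-r_{\varepsilon(i,-)}=\partial a_i+\partial b_i,\qquad
a_i\in A^{n-1}(V_{x_i}^h[1/t]),\quad b_i\in A^{n-1}(\kappa_{x_i}).$$
Let $\Lambda_i=K[z]\cap V_{x_i}$. By Lemma~\ref{type3}(3),
$A^{n-1}(\kappa_{x_i})=A^{n-1}(\Lambda_i/t)$. So $b_i$ also has a boundary
$c_i\in R^n(\Lambda_i)$. It restricts to $\partial b_i$ on $V_{x_i}^h$ and has zero image in
$A^n(\Lambda_i)$.

We have $\Lambda_i\subset\cO_x$ whenever $|P_i(x)|\le\rho_i$. For $x\ne x_i$ this follows
from Lemma~\ref{type3}(2). For $x=x_i$ it holds because $\cO_{x_i}=V_{x_i}$ by \eqref{alg}.

\emph{Step 3: the family.} The expression
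$$r'_\varepsilon=r_\varepsilon+\sum_{i:\ \varepsilon_i=-}c_i$$
thus defines a class on a sufficiently large chart at any point of $U_\varepsilon$. For a
rigid point $y\in U_\varepsilon$, let $\sigma(y)\in\tilde A^n(V_y)$ be the image of
$r'_\varepsilon(y)$. It maps to $s(y)$, and $\sigma$ lifts near every point other than the
$x_i$.

On $V_{x_i}^h$ we have $r'_{\varepsilon(i,+)}-r'_{\varepsilon(i,-)}=\partial a_i$, which has
zero image in $\tilde A^n(V_{x_i}^h)$ by \eqref{seq2}. Since $V_{x_i}=\cO_{x_i}$, the image
of the difference already vanishes in $\tilde A^n(B')$, for some chart $B$ at $x_i$ and some
\'etale $B$-algebra $B'$ with $B'/t=B/t$. For a rigid point $y\in\DD(B)$, the map $B\to V_y$
extends to $B'$ because $V_y$ is henselian. So $r'_{\varepsilon(i,+)}(y)$ and
$r'_{\varepsilon(i,-)}(y)$ have the same image in $\tilde A^n(V_y)$. Hence
$r'_{\varepsilon(i,+)}$ lifts $\sigma$ near $x_i$.
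\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (E2) the square \eqref{vsquare} gives a long exact sequence. Condition (a) says that it
breaks into short exact sequences
$$0\to A^n(W)\to A^n(W_\fp)\oplus A^n(W/\fp)\to A^n(\kappa(\fp))\to0.$$
In particular (L), applied to $W_\fp$, implies (a). By (E3) and (E5), condition (a) is
equivalent to Milnor excision for all the functors $R\Gamma_{\cdh}(-,\cA^n)$. It remains to
deduce strict homotopy invariance from (a).

By (E3) it suffices to prove that
\begin{equation}\label{goal}
R\Gamma_{\cdh}(V,\cA^n)\to R\Gamma_{\cdh}(\Aff^1_V,\cA^n)
\end{equation}
is an equivalence for every henselian valuation ring $V$ over $S$. Such a ring is the
filtered colimit of the henselizations of the rings $V\cap L$, where $L\subset\Frac V$ runs
over the finitely generated extensions of the relevant residue field of $S$. These rings have
finite rational rank by Abhyankar's inequality. So we may assume that $V$ has finite rank
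and countable value group. Both \eqref{vsquare} and its polynomial extension are Milnor
squares. By induction on the rank we may thus assume that the rank is at most one.

Lemma~\ref{ss} settles the case of a field. In rank one it reduces us to showing that a
section $s\in\cA^n(\Aff^1_V)$ with $s(0)=0$ vanishes. By the case of fields,
$s\in\cN(\Aff^1_V)$. Let $x\in\DD$, put $W=V_x^h$, and let $w\in W$ be the image of $z$. The
ring $W$ again has rank one and countable value group. Let $s'\in\cN(\Aff^1_W)$ be the
pull-back of $s$ along $V[z]\to W[z]$, $z\mapsto wz$. Proposition~\ref{key} over $W$ gives
$$s|_W=s'(1)=s'(0)=0.$$
Hence $s=0$ by Lemma~\ref{detect}, and \eqref{goal} is an equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{perfect}]
Every motivic spectrum over a perfect field satisfies (L) \cite[Cor.~1.3]{EHIK2}, so
Theorem~\ref{main} applies. Consequently the cdh cohomology with supports of $\cA^n$ is a
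cohomology theory on smooth $k$-varieties in the sense of \cite{P}. Let $\cO$ be the local
ring of a smooth variety at a closed point. By \cite[Thm.~9.1]{P}, the value of any such
theory on $\cO$ embeds in its value on $\Frac\cO$. Hence $H^i_{\cdh}(\cO,\cA^n)=0$ for
$i>0$, and then $A^n(\cO)=\cA^n(\cO)$ by (E4).

So on smooth varieties $\cA^n$ coincides with $\cA^n_{\mathrm{Zar}}$, hence with
$\cA^n_{\mathrm{Nis}}$, and the presheaves $H^i_{\cdh}(-,\cA^n)$ with $i>0$ vanish Zariski
locally. The Leray spectral sequences give the comparison.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixed}]
We check (L). In (1) take $E=KGL/m$, which represents homotopy $K$-theory $KH$ with
coefficients in $\ZZ/m$. Since $K=KH$ on valuation rings \cite{KM}, the sheaves $\cA^{-n}$
are those of the statement. We may assume $m=\ell^r$ with $\ell$ prime. If $\ell$ is
invertible in $\kappa$, then $K_n(W;\ZZ/m)=K_n(\kappa;\ZZ/m)$ by Gabber's rigidity theorem
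\cite{Ga}. If $\ell=\operatorname{char}\kappa$, then $K_n(\kappa;\ZZ/m)$ is generated by
symbols of units \cite{GL}, and these lift to $W$.

In (2), if $\kappa$ has characteristic $p$, then $A^n(\kappa)=0$. Otherwise $W$ is a
$\QQ$-algebra, and \cite[Cor.~1.3]{EHIK2} applies to $E'$.
\end{proof}

\begin{exa}\label{invisible}
Let $C$ be an elliptic curve over $\ZZ_{(p)}$ whose generic fibre has no complex
multiplication, and put $Y=C\times C$. By proper base change, the relative theory
$X\mapsto KH(X\times Y,X\times Y_{\mathbb F_p})$ is of the kind in
Corollary~\ref{mixed}(2). The group $A^1$ vanishes on every field, since smooth varieties
have no negative $K$-theory. But for $V=\ZZ_{(p)}^h$ we have
$$A^1(V)=\operatorname{coker}\bigl(K_0(Y_V)\to K_0(Y_{\mathbb F_p})\bigr)\ne0,$$
because the Picard number jumps from $3$ to $4$. So $\cA^1$ is a nonzero strictly homotopy
invariant sheaf that vanishes on all fields.
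\end{exa}

\section{Proof of Theorem \ref{sharp}}\label{s:sharp}

Corollary~\ref{perfect} and nil-invariance show that (iii) implies (i), and (i) implies
(ii). Suppose that (iii) fails. We construct an $E$ violating (ii).

If $g:S'\to S$ is the spectrum of a quotient of a local ring of $S$, then $g^*g_*\simeq
\mathrm{id}$ on $SH(S')$, by localization and continuity. So we may replace $S$ by $S'$. A
field of positive characteristic carrying a discrete valuation is imperfect. This leaves two
cases. In each we choose a henselian discrete valuation ring $V$ over $S$, a $KGL$-module
$M$ and a class $\theta\in\pi_1M(S)$. We write $K$, $\kappa$ and $t$ for the fraction field,
the residue field and a uniformizer of $V$.

\emph{Case 1: $S=\Spec k$ with $k$ imperfect of characteristic $p$.} Choose $a\in k-k^p$
and put $k'=k(a^{1/p})$. Let $V$ be the henselization of $k[u]$ at $t=u^p-a$, so that
$\kappa\cong k'$. Let $M$ be the cofibre of $KGL\to\pi_*KGL$, where
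$\pi:\Spec k'\to\Spec k$. Thus $M(X)$ is the cofibre of $KH(X)\to KH(X_{k'})$. Let $\theta$
be the image of $a^{1/p}\in K_1(k')$. Put $d=p$.

\emph{Case 2: $S=\Spec\cO$ with $\cO$ a one-dimensional local domain of characteristic
zero.} Let $V$ be the henselization of a discrete valuation ring of $\Frac\cO$ dominating
$\cO$. Let $M=j_!KGL$, where $j$ is the inclusion of the generic point. Choose
$u\in1+\fm_{\cO}$ of infinite order, and let $\theta$ lift its class in $KH_1(\cO)$. Put
$d=0$.

In both cases $M$ vanishes on $\kappa$-schemes; in Case 1 this follows from nil-invariance.
Define
$$E=\fib\bigl(KGL\xrightarrow{\ \theta\ }M[-1]\bigr).$$
Then $E=KH$ on $\kappa$-schemes. For a discrete valuation ring $W$ over $S$, the image of
$A^{-1}(W)\to K_1(W)=W^\times$ consists of the units $g$ with $g\cdot\theta=0$ in
$\pi_2M(W)$.

Let $Y\to\Aff^1_V$ be the blow-up of the point $t=z=0$. Let $D\cong\Pro^1_\kappa$ be the
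exceptional curve, with generic point $\eta$.

\begin{lem}\label{orders}
Let $W$ be the henselian local ring of an \'etale $Y$-scheme at a point over $\eta$, with
residue field $L$. Let $g\in W^\times$ satisfy $g\cdot\theta=0$. Then $v(\bar g)\in d\ZZ$
for every valuation $v:L^\times\to\ZZ$ trivial on $\kappa$.
\end{lem}

\begin{proof}
Put $F=\Frac W$. In Case 1 the field $F$ is separable over $k$, so $F'=F\otimes_kk'$ is a
field. The hypothesis implies that $\{a^{1/p},g\}\in K_2(F')$ comes from $K_2(F)$. Apply
$d\log$, with values in $\Omega^2_{F'/\ZZ}$, and contract with the $F$-derivation of $F'$
sending $a^{1/p}$ to $1$. The contraction kills the forms coming from $F$. Hence the
differential of $g$ vanishes in $\Omega^1_{F'/\ZZ}$, and $g$ is a $p$-th power in $F'$. The
uniformizer $t$ of $W$ equals $(u-a^{1/p})^p$, so $F'/F$ is totally ramified and $F'$ has
residue field $L$. Thus $\bar g\in L^{\times p}$.

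In Case 2 we have $\{u,g\}=0$ in $K_2(F)$, hence in $K_2(F_1)$ for some finite extension
$F_1$ of $K(z)$ containing $g$. Since $u$ has infinite order, the tame symbols at the places
of $F_1/K$ show that $g$ has no zeros or poles. So $g$ is algebraic over $K$, and $\bar g$
is algebraic over $\kappa$.
\end{proof}

Suppose that all the sheaves $\cA^n$ of $E$ are homotopy invariant. By Lemma~\ref{ss},
$H^2_{\cdh}(\Aff^1_V,\cA^{-1})=0$. The exact sequence of the blow-up then shows that
$$H^1_{\cdh}(Y,\cA^{-1})\to H^1_{\cdh}(D,\cA^{-1})=\Pic D$$
is surjective. The last equality holds because the henselian local rings of a regular curve
are valuation rings. Let $c$ be a class mapping to $\cO_D(1)$.

Every cdh cover of $Y$ is refined by a Nisnevich cover of a proper cdh cover
\cite[\S5]{SV}. So there are an integral scheme $Y'$, proper and birational over $Y$, and a
Nisnevich cover $U\to Y'$ on which $c$ vanishes. Thus $c|_{Y'}$ is given by a cocycle in
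$\cA^{-1}(U\times_{Y'}U)$. The map $Y'\to Y$ is an isomorphism near $\eta$, and $D$ lifts to
$Y'$ by properness. Restricting the cocycle, we obtain a transition function
$\gamma\in\cO^\times(U_D\times_DU_D)$ for $\cO_D(1)$. At each generic point, $\gamma$ is the
residue class of a unit $g$ as in Lemma~\ref{orders}.

A splitting of $U_D\to D$ over $\eta$ gives a rational section of $\cO_D(1)$. For a closed
point $q\in D$, a splitting over $\cO^h_{D,q}$ gives a local generator. The ratio of the two
is the pull-back of $\gamma$ along a map $\Spec\Frac\cO^h_{D,q}\to U_D\times_DU_D$, whose
image is a generic point. By Lemma~\ref{orders}, the order of the section at $q$ lies in
$d\ZZ$. Hence $1=\deg\cO_D(1)\in d\ZZ$, a contradiction. \qed

\section{Appendix: proof of Lemma \ref{type3}}

Fix a root $\alpha\in\bar K$ of $P$ and put
$\psi(r)=\prod_{\alpha'}\max(r,|\alpha-\alpha'|)$, the product over all roots of $P$ with
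multiplicity. This is an increasing homeomorphism of $[0,1]$. The number
$r_0=\psi^{-1}(\rho)$ does not lie in $|\bar K|$.

Let $y\in\DD$. The roots of $P$ are conjugate under isometries of $\bar K$. So $y$ extends
to $\bar K[z]$ in such a way that $\alpha$ is a root nearest to $z$. With
$r=|z-\alpha|_y$, the ultrametric inequality gives $|P(y)|=\psi(r)$ and
$$|z-c|_y\le\max(r,|\alpha-c|)\qquad(c\in\bar K).$$
If $|P(y)|=\rho$, then $r=r_0\ne|\alpha-c|$, so equality holds for all $c$. Thus $y$ is the
restriction $x$ of the Gauss norm with centre $\alpha$ and radius $r_0$. The residue field
of this norm on $\bar K(z)$ is that of $\bar K$. This proves (1). If $|P(y)|\le\rho$, then
$r\le r_0$, and factoring $F$ over $\bar K$ gives $|F(y)|\le|F(x)|$. The converse is the
case $F=P$. This proves (2).

For (3) we use MacLane's expansion in a key polynomial. The kernel of $\Lambda\to\kappa_x$
is the radical of $t\Lambda$. The image is a $\kappa$-subalgebra of an algebraic extension
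of $\kappa$, hence a field. We must show that it is all of $\kappa_x$.

Let $\varphi\in K[z]$ be a nonzero polynomial of least degree with
$|\varphi(x)|\notin|\bar K^\times|$. Any nonzero $F\in K[z]$ can be written as
$\sum_jF_j\varphi^j$ with $\deg F_j<\deg\varphi$, and the nonzero terms have pairwise
distinct absolute values at $x$. If $|F(x)|=|G(x)|\neq0$, the dominant terms of $F$ and $G$
have the same index $j$. So $F/G$ and $F_j/G_j$ have the same residue class. Choose $e\ge1$
and $c\in K^\times$ with $|G_j(x)|^e=|c|$. That residue class is the quotient of the classes
of $F_jG_j^{e-1}/c$ and $G_j^e/c$, and both of these polynomials lie in $\Lambda$. \qed

\end{document}
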